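\documentclass[a4paper,10pt]{article}
\usepackage{a4wide,amsmath,amssymb,amsthm,enumerate}

\newcommand{\R}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\E}{\mathcal{E}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\I}{\mathcal{I}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\QQ}{\mathcal{Q}}
\newcommand{\Y}{\mathcal{Y}}
\newcommand{\Err}{\mathrm{Err}}
\newcommand{\bd}{\mathbf{d}}
\newcommand{\be}{\mathbf{e}}
\newcommand{\bj}{\mathbf{j}}
\newcommand{\nloc}[1]{\|#1\|_{\mathrm{loc}}}
\DeclareMathOperator{\dv}{div}

\theoremstyle{plain}
\newtheorem{theo}{Theorem}[section]
\newtheorem*{theobis}{Theorem}
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lem}[theo]{Lemma}
\newtheorem{cor}[theo]{Corollary}
\newtheorem{claim}[theo]{Claim}
\theoremstyle{definition}
\newtheorem{defi}[theo]{Definition}
\newtheorem{rem}[theo]{Remark}
\newtheorem*{notation}{Notation}
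\numberwithin{equation}{section}

\title{Construction and unconditional classification of multi-solitons for the 5D energy-critical wave equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the focusing energy-critical wave equation
\[ \partial_t^2u-\Delta u=|u|^{4/3}u,\quad (t,x)\in\R\times\R^5, \]
and its solutions which converge in the energy space, as $t\to+\infty$, to a sum of travelling waves with distinct velocities. Martel and Merle recently classified these solutions for ground states, under an assumption on the rate of convergence. We obtain the classification with no assumption on the rate, and for arbitrary nondegenerate steady states. The solutions form a family whose dimension is the sum of the Morse indices of the profiles, and any two of them are exponentially close. The proof extends to several waves the scheme used by Combet for one soliton of the supercritical gKdV equation. The main new point is that the convergence of the positions forces the energy of the remainder to be integrable in time, which is exactly what a sharp monotonicity formula requires.
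\end{abstract}

\section{Introduction}

\subsection{The energy-critical wave equation}

This paper deals with the equation
\begin{equation}\label{NLW}\tag{NLW}
\partial_t^2u-\Delta u=f(u),\qquad f(u)=|u|^{4/3}u,\qquad (t,x)\in\R\times\R^5 .
\end{equation}
We write $\vec u=(u,\partial_tu)$, and $\|\cdot\|$ denotes the norm of $\E=\dot H^1\times L^2$. By a solution on an interval $I$, we mean that $\vec u\in C(I,\E)$ and that $u\in X(I')=L^{7/3}(I',L^{14/3})$ for all compact $I'\subset I$. The Cauchy problem is locally well posed in this class (see \cite{KM}), and the energy
\[ E(\vec u)=\int \tfrac12(\partial_tu)^2+\tfrac12|\nabla u|^2-F(u),\qquad F(u)=\tfrac3{10}|u|^{10/3}, \]
is conserved.

A \emph{steady state} is a nonzero solution $Q\in\dot H^1$ of $-\Delta Q=f(Q)$. Its \emph{index} $n(Q)\geq1$ is the number of negative eigenvalues of $L_Q=-\Delta-f'(Q)$, counted with multiplicity. The conformal group, generated by isometries, dilations and the Kelvin transform, acts on steady states. Following Duyckaerts, Kenig and Merle \cite{DKM}, we call $Q$ \emph{nondegenerate} if the kernel of $L_Q$ in $\dot H^1$ is the tangent space to the orbit of $Q$. The ground state $W=(1+|x|^2/15)^{-3/2}$ is nondegenerate of index one, and Musso and Wei \cite{MW} gave sign-changing examples.

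For $\ell\in\R^5$ with $|\ell|<1$, let $\gamma=(1-|\ell|^2)^{-1/2}$, and let $\Gamma_\ell$ be the linear map which multiplies $\ell$ by $\gamma$ and fixes $\ell^\perp$. Then $Q(\Gamma_\ell(x-\ell t))$ is a solution of \eqref{NLW}, of energy $\gamma E(Q,0)$. These travelling waves are the profiles which appear in the soliton resolution theorem of \cite{DJKM}.

In the whole paper, we fix nondegenerate steady states $Q_1,\dots,Q_K$ and \emph{distinct} velocities $\ell_1,\dots,\ell_K$ in the open unit ball, and we set
\[ R^0(t,x)=\sum_{k=1}^KQ_k\big(\Gamma_{\ell_k}(x-\ell_kt)\big). \]
Signs, scales and positions are included in the choice of the $Q_k$. A \emph{multi-soliton} is a solution of \eqref{NLW}, defined for large $t$, such that
\begin{equation}\label{conv}
\lim_{t\to+\infty}\|\vec u(t)-\vec R^0(t)\|=0 .
\end{equation}

For ground states, Martel and Merle constructed multi-solitons when $K=2$ or the velocities are collinear \cite{MM1}, and later for all velocities \cite{MM3}. They studied their collisions in \cite{MM2}. Yuan \cite{Yuan} constructed multi-solitons from sufficiently decaying excited states with collinear velocities. Very recently, Martel and Merle \cite{MM4} classified the multi-solitons built on ground states, under the additional assumption of an explicit rate in \eqref{conv}; see \cite[(1.6)]{MM4}. As they point out, no such assumption is needed for some other equations. Our goal is to classify all the solutions satisfying \eqref{conv}.

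\subsection{The generalized Korteweg--de Vries equation case}

Our model is the following result of Combet on $\partial_tu+\partial_x^3u+\partial_x(u^p)=0$, with $p>5$ an integer. Here $Q(x-t)$ is the soliton, and $e^{-e_0t}\Y_+$ is the decaying mode of the linearized flow.

\begin{theobis}[\cite{Co1}]
There are solutions $U^A$, $A\in\R$, with $U^A(t,\cdot+t)=Q+Ae^{-e_0t}\Y_+ +O(e^{-2e_0t})$ as $t\to+\infty$. Any solution such that $\inf_y\|u(t)-Q(\cdot-y)\|_{H^1}\to0$ is a space translate of one of them.
\end{theobis}

The proof, which builds on work of Duyckaerts with Merle \cite{DM} and with Roudenko \cite{DR}, rests on the following idea. A conserved functional is coercive up to the projections $\alpha^\pm$ of the remainder on two eigenfunctions of the adjoint linearized operator. These projections satisfy a hyperbolic differential system. Hence the whole remainder is controlled by the decaying projection $\alpha^-$, and a rate follows from mere convergence. The same coercivity, applied to the difference of two solutions, then leads to uniqueness.

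For several gKdV solitons, unconditional results are due to Martel \cite{Ma} and Combet \cite{Co2}. They use monotonicity properties specific to one-way propagation. Chen and Jendrej \cite{CJ} obtained an unconditional classification for the Klein--Gordon equation in dimension three by dispersive estimates. For results on the Schr\"odinger equation under a decay assumption, see \cite{CF,CSZ}. In all these cases the solitons decay exponentially, while here they decay in general like $|x|^{-3}$.

\subsection{Main result and outline of the paper}

\begin{theo}\label{main}
Let $n=n(Q_1)+\dots+n(Q_K)$. There exist $T_0,C,e>0$ such that the following holds.
\begin{enumerate}
\item \emph{(Existence of a family of multi-solitons).} For all $T\geq T_0$, there are solutions $U_T^A$ of \eqref{NLW} on $[T,+\infty)$, indexed by $A\in\R^n$ with $|A|<T^{-2}$, such that for all $t\geq T$,
\[ \|\vec U_T^A(t)-\vec R^0(t)\|\leq \frac Ct,\qquad \|\vec U_T^A(t)-\vec U_T^{A'}(t)\|\leq C\exp(-e(t-T))\,|A-A'| , \]
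and $|A-A'|\leq C\|\vec U_T^A(T)-\vec U_T^{A'}(T)\|$.
\item \emph{(Classification of multi-solitons).} Let $u$ be any solution of \eqref{NLW} satisfying \eqref{conv}. Then for all $T$ large enough, there is a unique $A$ such that $u=U_T^A$ on $[T,+\infty)$.
\end{enumerate}
\end{theo}

\begin{rem}
For ground states, $n=K$, and the theorem removes the decay assumption of \cite{MM4}. For several excited states, we know of no previous classification, and existence is new outside the setting of \cite{Yuan}. The families $(U^A_T)$ glue together into one copy of $\R^n$ (corollary \ref{global}). No earlier result on multi-solitons is used in the proof.
\end{rem}

There are two obstacles to the scheme of \cite{Co1}. First, no conserved functional controls the remainder $\eps$ around waves with different velocities. A localized functional $\mathcal H\simeq\|\eps\|^2$ has a derivative of size $\mathcal H/t$, which gives nothing without a rate. We show that $t\mathcal H$ can be made nondecreasing up to integrable errors, so that it suffices to know that $\liminf t\|\eps(t)\|^2=0$. We then derive this from \eqref{conv}. The energy of $\eps$ is taken from the kinetic energy of the waves, and so it slows them down. Since their shifts stay bounded, $\int^{\infty}\|\eps\|^2dt$ must be finite.

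Second, the waves interact at order $t^{-3}$, and this makes the natural estimate on the difference of two multi-solitons scale-critical. We gain the missing small constant by a duality argument.

Section \ref{sec:prelim} collects the preliminary results, and section \ref{sec:energy} contains the energy estimate. We construct the solutions $U_T^A$ in section \ref{sec:constr}, and we prove in section \ref{sec:uniq} that there is no other multi-soliton.

\section{Preliminary results}\label{sec:prelim}

Note that $f''$ is H\"older continuous of exponent $\frac13$. By elliptic regularity for $Q$ and its Kelvin transform (see \cite{DKM}), a steady state corresponds by stereographic projection to a $C^4$ function on $\mathbb S^5$, where the conformal group acts smoothly. Hence nondegeneracy gives a family of steady states $Q_k^{p_k}$, defined for small $p_k\in\R^{d_k}$, such that $Q_k^0=Q_k$, the components of $\partial_{p_k}Q_k^{p_k}|_{p_k=0}$ form a basis of $\ker L_{Q_k}$, and
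\begin{equation}\label{decay}
|\partial_{p_k}^a\partial_x^bQ_k^{p_k}(x)|\leq C\langle x\rangle^{-3-|b|}\qquad\text{for }|a|+|b|\leq4 .
\end{equation}
The energy of $Q_k^{p_k}$ does not depend on $p_k$.

\begin{notation}
\begin{enumerate}[(a)]
\item Constants $c,C>0$ depend only on the $Q_k$ and $\ell_k$, unless a subscript says otherwise. Time is always large, and $p=(p_1,\dots,p_K)$ is small.
\item We set $\xi_k=x-\ell_kt$, $\rho_k=\langle\xi_k\rangle^{-1}$ and $\rho=\sum\rho_k$. We use Hardy's inequality $\|\rho v\|_{L^2}\leq C\|\nabla v\|_{L^2}$ and the embedding $\dot H^1\subset L^{10/3}$ without mention.
\item We set $R_k=Q_k^{p_k}(\Gamma_{\ell_k}\xi_k)$, $\vec R_k=(R_k,-\ell_k\cdot\nabla R_k)$, $R=\sum R_k$, $\vec R=\sum\vec R_k$, and
\[ Z_k=\partial_{p_k}R_k,\quad \vec Z_k=\partial_{p_k}\vec R_k,\quad V_k=f'(R_k),\quad G=f(R)-\sum f(R_k). \]
A superscript $0$ on these functions means $p=0$. The components of $Z_k$ are in the kernel of $L_k=-\Delta+(\ell_k\cdot\nabla)^2-V_k$.
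\item For pairs, $\langle v,w\rangle=\int v_1w_1+v_2w_2$. For $w\in\E$, we set $\bd(w)=\frac12(w_2^2+|\nabla w_1|^2)$ and
\[ \Phi=F(R+w_1)-F(R)-f(R)w_1,\quad N=f(R+w_1)-f(R),\quad N_2=N-f'(R)w_1 . \]
\end{enumerate}
\end{notation}

\begin{claim}
For $j\neq k$, one has $\rho_j\rho_k\leq C\rho/t$ and $\int\rho_j^4\rho_k^3\leq Ct^{-2}$. Moreover,
\begin{equation}\label{inter}
|G|+|\partial_pG|+\rho_k^3|f'(R)-V_k|\leq Ct^{-3}\rho^4,\qquad |\partial_p^2G|\leq Ct^{-1}\rho^4 .
\end{equation}
If $\|w\|\leq1$, then
\begin{gather}
|N_2|\leq C(\rho w_1^2+|w_1|^{7/3}),\qquad \|N\|_{L^{10/7}}\leq C\|w\|,\qquad \|N_2\|_{L^{10/7}}\leq C\|w\|^2,\label{nl1}\\
\big\|2\Phi-\textstyle\sum V_kw_1^2\big\|_{L^1}+\big\|Nw_1-\sum V_kw_1^2\big\|_{L^1}\leq C(t^{-1}+\|w\|)\|w\|^2 .\label{nl2}
\end{gather}
\end{claim}

\begin{proof}
We have $|\xi_j|+|\xi_k|\geq ct$, and $|x|^{-4}*|x|^{-3}=C|x|^{-2}$ in $\R^5$. Since $\partial_{p_k}G=(f'(R)-V_k)Z_k$, the first quantity in \eqref{inter} is at most $C\sum_{i\neq j}\rho_i^4\rho_j^3$. For the second one, use also $|f''(R)-f''(R_k)|\leq C\sum_{j\neq k}\rho_j$. The other bounds follow from Taylor's formula, H\"older's inequality and $|f'(R)-\sum V_k|\leq C\sum_{j\neq k}\rho_j\rho_k^3\leq C\rho^2/t$.
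\end{proof}

We also recall the standard perturbation lemma (see \cite{KM}). It follows from the Strichartz estimate in $X$ and from $\|f(u)-f(U)\|_{L^1L^2}\leq C(\|u\|_X+\|U\|_X)^{4/3}\|u-U\|_X$.

\begin{lem}\label{cauchy}
For all $M>0$, there are $\delta_M,C_M>0$ with the following property. Let $\vec U\in C(I,\E)$ with $\|U\|_{X(I)}\leq M$, let $t_0\in I$ and $v\in\E$, and suppose that
\[ \eta:=\|v-\vec U(t_0)\|+\|\partial_t^2U-\Delta U-f(U)\|_{L^1(I,L^2)}\leq\delta_M . \]
Then the solution with $\vec u(t_0)=v$ exists on $I$, and $\sup_I\|\vec u-\vec U\|+\|u-U\|_{X(I)}\leq C_M\eta$.
\end{lem}

By \eqref{inter}, this applies to $U=R$ with $p$ constant, on intervals of bounded length, with constants uniform in $t$.

\subsection{The linearized operator around a travelling wave}

In this section we fix $k$, we write $\ell=\ell_k$ and $n_k=n(Q_k)$, and we work in the variable $\xi=\xi_k$. Let
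\[ H_kv=\big(-\Delta v_1-V_k^0v_1-\ell\cdot\nabla v_2,\ v_2+\ell\cdot\nabla v_1\big),\qquad J(v_1,v_2)=(v_2,-v_1),\qquad \LL_k=JH_k . \]
The linearized equation in the moving frame is $\partial_tv=\LL_kv$. We have
\[ \langle H_kv,v\rangle=\int v_1L_k^0v_1+\int(v_2+\ell\cdot\nabla v_1)^2, \]
and $L_k^0$ is $L_{Q_k}$ in the variable $\Gamma_\ell\xi$. So this form is a compact perturbation of a coercive form on $\E$, its index is $n_k$, and its kernel is spanned by the components of $\vec Z_k^0$.

We fix $\phi_k\in C_c^\infty(\R^5,\R^{d_k})$ with $\int Z_k^0\otimes\phi_k=\mathrm{Id}$. A \emph{test pair} is a pair of $C^2$ functions which decay exponentially, together with their derivatives up to order two. The next lemma is of a known type \cite{MM1,CM,Yuan}; we include a proof.

\begin{lem}\label{spec}
There are $e_i>0$ and test pairs $\Psi_i^\pm$, $1\leq i\leq n_k$, such that the forms $\alpha_i^\pm=\langle\Psi_i^\pm,\cdot\rangle$ have the following properties.
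\begin{enumerate}[(i)]
\item $\alpha_i^\pm(\LL_kv)=\pm e_i\alpha_i^\pm(v)$ and $\alpha_i^\pm(\vec Z_k^0)=0$.
\item The $\alpha_i^\pm$ and the components of $v\mapsto\int v_1\phi_k$ are linearly independent.
\item For all $v\in\E$, $\langle H_kv,v\rangle\geq c\|v\|^2-C\sum_{i,\pm}\alpha_i^\pm(v)^2-C|\int v_1\phi_k|^2$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $Y_1,\dots,Y_{n_k}$ be independent eigenfunctions, with $L_{Q_k}Y_i=-\kappa_i^2Y_i$ and $\kappa_i>0$. The derivatives of $Y_i$ up to order three are $O(e^{-\kappa|x|})$ for all $\kappa<\kappa_i$. Let $e_i=\kappa_i/\gamma$. The Lorentz transform of $e^{\pm\kappa_it}Y_i$ is $e^{\pm e_it}y_i^\pm(\xi)$, where
\[ y_i^\pm(\xi)=e^{\mp\kappa_i\ell\cdot\Gamma_\ell\xi}\,Y_i(\Gamma_\ell\xi). \]
Since $|\ell|<1$, $\vec Y_i^\pm=(y_i^\pm,(\pm e_i-\ell\cdot\nabla)y_i^\pm)$ is a test pair, and $\LL_k\vec Y_i^\pm=\pm e_i\vec Y_i^\pm$. Set $\Psi_i^\pm=H_k\vec Y_i^\mp=\pm e_iJ\vec Y_i^\mp$. Then (i) follows from the antisymmetry of $J$.

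Let $\Y^\pm$ be the span of the $\vec Y_i^\pm$. These spaces have dimension $n_k$, and the sum $\Y^++\Y^-+\ker H_k$ is direct. By (i), the form $\langle H_k\cdot,\cdot\rangle$ vanishes identically on $\Y^+$ and on $\Y^-$. Since its index is $n_k$, any space of dimension $n_k+1$ on which it vanishes contains a nonzero element of $\ker H_k$. Hence no nonzero vector of $\Y^+$ is $H_k$-orthogonal to $\Y^-$, and the form has signature $(n_k,n_k)$ on $\Y^+\oplus\Y^-$. With (i), this gives (ii).

It also follows that the form is nonnegative on the orthogonal complement $\{\alpha^\pm=0\}$, and vanishes there only on $\ker H_k$. So it is positive definite on $\{\alpha^\pm=0,\ \int v_1\phi_k=0\}$, hence coercive there by compactness. This gives (iii).
\end{proof}

The following lemma will provide the small constant in the uniqueness proof. It is an abstract version of the truncated corrections of the scaling parameter used, for instance, in \cite{JL}. Since $Z_k^0\in L^2$, we can define on $\E$ the bounded linear maps
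\[ \mu_k(v)=\int(v_2+\ell\cdot\nabla v_1)\phi_k,\qquad b_k^0(v)=\int(v_2-\ell\cdot\nabla v_1)Z_k^0 . \]

\begin{lem}\label{dual}
Let $\delta>0$, and let $\mu$ be a component of $\mu_k$. There is a test pair $\Psi$ with $\langle\Psi,\vec Z_k^0\rangle=0$ such that
\[ \forall v\in\E,\qquad |\mu(v)-\langle\Psi,\LL_kv\rangle|\leq\delta\|v\|+C_\delta|b_k^0(v)| . \]
\end{lem}

\begin{proof}
Consider the subspace of $\E^*$ spanned by the components of $b_k^0$ and by the forms $\langle\Psi,\LL_k\cdot\rangle$, where $\Psi\in C_c^\infty$ and $\langle\Psi,\vec Z_k^0\rangle=0$. We claim that $\mu$ is in its closure. By the Hahn--Banach theorem, it suffices to check that $\mu(v)=0$ whenever $v\in\E$ is annihilated by this subspace.

For such a $v$, we have $\LL_kv=\lambda\cdot\vec Z_k^0$ in the sense of distributions, for some $\lambda\in\R^{d_k}$. Hence $\langle H_kv,v\rangle=\lambda\cdot b_k^0(v)=0$, and $\alpha_i^\pm(v)=0$ by lemma \ref{spec}(i). Subtract from $v$ the element of $\ker H_k$ which makes $\int v_1\phi_k$ vanish. Then lemma \ref{spec}(iii) shows that $v\in\ker H_k$, and so $\mu(v)=0$.
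\end{proof}

From now on, $\phi_k$ and the test pairs attached to the $k$-th wave are evaluated at $\xi_k$. We gather the forms of all the waves in two vectors $\alpha^\pm\in\R^n$, we write $|\alpha|^2=|\alpha^+|^2+|\alpha^-|^2$, and $e_0$ denotes the smallest of all the $e_i$.

\subsection{Localized coercivity}

As in \cite{MM1}, we localize with a small power of the distance. For $0<\nu\leq\frac14$, let
\[ \|w\|_k^2=\int\rho_k^{2\nu}\big(w_2^2+|\nabla w_1|^2+\rho_k^2w_1^2\big),\qquad \nloc w^2=\sum_k\|w\|_k^2\leq C\|w\|^2 . \]
Let $\theta$ be smooth, with $0\leq\theta\leq1$, $\theta(y)=1$ for $|y|\leq1$ and $\theta(y)=0$ for $|y|\geq2$. We set $\psi_k=\rho_k^{2\nu}\theta(\xi_k/r)$ and $\psi=\sum\psi_k$, where $r\geq1$ will be either a constant or a fixed multiple of $t$. In both cases,
\begin{equation}\label{psi}
|\nabla_{t,x}\psi_k|\leq C\rho_k(\nu\rho_k^{2\nu}+r^{-2\nu}),\qquad 0\leq1-\psi_k\leq2\nu\log\langle\xi_k\rangle+\mathbf 1_{|\xi_k|\geq r}.
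\end{equation}
Since $\langle x\rangle^{-11/4}\log\langle x\rangle\in L^2(\R^5)$, the Cauchy--Schwarz inequality gives
\begin{equation}\label{tail}
\int(1-\psi_k)\rho_k^3\big(|w_2|+|\nabla w_1|+\rho_k|w_1|\big)\leq C\nu\|w\|_k+Cr^{-1/2}\|w\| .
\end{equation}
Here and in the rest of section \ref{sec:prelim}, the constants do not depend on $\nu$ and $r$.

\begin{lem}\label{coer}
If $\nu$ is small enough and $\int w_1\phi_k=0$, then
\[ \QQ_k(w):=\int\psi_k\big(\bd(w)+w_2\,\ell_k\cdot\nabla w_1\big)-\frac12\int V_k^0w_1^2\geq c\|w\|_k^2-C|\alpha(w)|^2-Cr^{-2\nu}\|w\|^2 . \]
\end{lem}

\begin{proof}
Replacing $\psi_k$ by $\rho_k^{2\nu}$ costs $Cr^{-2\nu}\|w\|^2$. Let $v=\rho_k^\nu w$. Since $|\nabla v_1-\rho_k^\nu\nabla w_1|\leq\nu\rho_k|v_1|$, the norms $\|v\|$ and $\|w\|_k$ are comparable. Using also $1-\rho_k^\nu\leq\nu\log\langle\xi_k\rangle$, we see that the modified expression equals $\frac12\langle H_kv,v\rangle+O(\nu)\|v\|^2$. For the same reason, the values at $v$ and at $w$ of the linear forms of lemma \ref{spec} differ by $O(\nu)\|v\|$. We conclude by lemma \ref{spec}(iii).
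\end{proof}

\subsection{Decomposition of a solution around $R^0$}

The matrix $(\int Z_j\otimes\phi_k)_{j,k}$ is $\mathrm{Id}+O(|p|+t^{-3})$. By the implicit function theorem, as long as $\vec u(t)$ is close to $\vec R^0(t)$, there is a unique small $p(t)$ such that
\begin{equation}\label{decomp}
\vec u(t)=\vec R(t;p(t))+\eps(t),\qquad \int\eps_1\phi_k=0\quad\text{for all }k .
\end{equation}
The map $\vec u\mapsto(p,\eps)$ is bi-Lipschitz, uniformly in $t$, and it sends $\vec R^0$ to $0$. If $u$ is a solution, then $p$ is $C^1$, and $w=\eps$ satisfies
\begin{equation}\label{sys}
\partial_tw=(w_2,\ \Delta w_1+N)-\sum_km_k\cdot\vec Z_k+g,\qquad \int w_1\phi_k=0\quad\text{for all }k,
\end{equation}
with $m=\dot p$ and $g=(0,G)$.

The difference of two remainders will satisfy the same system with other $m$ and $g$. So we consider \eqref{sys} for general $p\in C^1$, $m\in C^0$, $g\in L^1_{\mathrm{loc}}\E$ and $w\in C^0\E$, with $w_1$ locally in $X$. We always assume that
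\begin{equation}\label{small}
t\geq T_0,\qquad |p|+\|w\|\leq\delta_0,\qquad |\dot p|\leq1,
\end{equation}
where $T_0$ is large and $\delta_0$ is small. We write $\alpha^\pm(t)$ for $\alpha^\pm(w(t))$.

\begin{lem}
Under \eqref{sys} and \eqref{small}, one has
\begin{equation}\label{mod}
|m|\leq C(\nloc w+\|g_1\|_{\dot H^1}),\qquad |m_k-\mu_k(w)|\leq C\big((|p|+t^{-3})\|w\|+\|g_1\|_{\dot H^1}\big).
\end{equation}
Let $D=|p|\nloc w+t^{-3}\|w\|+\|w\|^2+\|g\|$. If $\Psi$ is a test pair attached to the $k$-th wave and $\langle\Psi,\vec Z_k^0\rangle=0$, then
\begin{equation}\label{test}
\Big|\frac d{dt}\langle\Psi,w\rangle-\langle\Psi,\LL_kw\rangle\Big|\leq C_\Psi D .
\end{equation}
In particular, with $\beta=|\alpha^+|^2-|\alpha^-|^2$,
\begin{equation}\label{ode}
|\dot\alpha_i^\pm\mp e_i\alpha_i^\pm|\leq CD,\qquad \dot\beta\geq2e_0|\alpha|^2-C\nloc wD .
\end{equation}
\end{lem}

\begin{proof}
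Differentiating the orthogonality condition gives $\sum_j\int(m_j\cdot Z_j)\phi_k=\mu_k(w)+\int g_1\phi_k$, whence \eqref{mod}. The difference in \eqref{test} equals
\[ \int\Psi_2\big[(V_k-V_k^0)w_1+(f'(R)-V_k)w_1+N_2\big]-\sum_jm_j\cdot\langle\Psi,\vec Z_j\rangle+\langle\Psi,g\rangle . \]
We have $|V_k-V_k^0|\leq C|p|\rho_k^4$ and $\langle\Psi,\vec Z_j\rangle=O(|p|+t^{-3})$ for all $j$. So \eqref{test} follows from \eqref{inter}, \eqref{nl1} and \eqref{mod}. Finally, \eqref{ode} follows from lemma \ref{spec}(i) and $|\alpha|\leq C\nloc w$.
\end{proof}

\section{A sharp energy estimate}\label{sec:energy}

The next proposition replaces the conservation law used in \cite{Co1}: it controls $w$ by its decaying projection $\alpha^-$. It is essential that the power of $S$ is exactly $\frac12$.

\begin{prop}\label{energy}
There exist $T_0,\delta_0,C_0>0$ such that, if \eqref{sys} and \eqref{small} hold on $[T,S]$ and
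\[ \int_T^S\|w\|^2dt\leq1,\qquad \int_T^S|m-\dot p|\,dt\leq\delta_0, \]
then
\[ \sup_{[T,S]}t^{1/2}\|w(t)\|\leq C_0\Big(S^{1/2}\|w(S)\|+T^{1/2}|\alpha^-(T)|+\int_T^St^{1/2}\|g\|\,dt\Big). \]
\end{prop}

We use the classical dilation identity in the light cone (see \cite{SS}), corrected near each wave. The idea of a multiplier whose velocity is $\ell_k$ near the $k$-th wave and of the form $x/t$ in between comes from \cite{MM1}.

Take $r=\sigma t$ in the definition of $\psi_k$, where $\sigma>0$ is such that the balls $|y-\ell_k|\leq2\sigma$ are disjoint and contained in the open unit ball. Define
\begin{gather*}
\G_0=\int_{|x|<t}\big[t\,\bd(w)+w_2(x\cdot\nabla w_1+2w_1)\big]+\int_{|x|=t}w_1^2,\qquad \G_k=\int\psi_kw_2(\xi_k\cdot\nabla w_1+2w_1),\\
\G=\G_0-\sum_{k=1}^K\G_k-t\int_{|x|<t}\Phi .
\end{gather*}
By the divergence theorem,
\begin{equation}\label{trace}
\int_{|x|=t}w_1^2=\frac1t\int_{|x|<t}(5w_1^2+2w_1\,x\cdot\nabla w_1)\leq Ct\|w\|^2 ,
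\end{equation}
and so $|\G|\leq Ct\|w\|^2$.

\subsection{Monotonicity in the light cone}

\begin{lem}\label{mono}
One can fix $\nu>0$ and $C'>0$ such that, for $\delta_0$ small and $T_0$ large, in the sense of distributions,
\[ \frac d{dt}(\G+C'\beta)\geq-C\big(t^{-2\nu}+\|w\|^{1/3}+t|m-\dot p|\big)\|w\|^2-Ct\|w\|\|g\| . \]
\end{lem}

\begin{proof}
Write $\partial_tw=(w_2,\Delta w_1)+(0,N)+h$, with $h=g-\sum m_k\cdot\vec Z_k$. For the quadratic functionals, the computations below are justified by density, since $(0,N)+h\in L^1_{\mathrm{loc}}\E$. For the last term of $\G$, they are justified because $\Phi\in W^{1,1}_{\mathrm{loc}}$ in space-time. We denote by $\Err$ any quantity bounded by
\[ C(\nu+|p|)\nloc w^2+C\big(t^{-2\nu}+\|w\|^{1/3}+t|m-\dot p|\big)\|w\|^2+Ct\|w\|\|g\|, \]
with $C$ independent of $\nu$. Let $B=x-\sum\psi_k\xi_k$. The supports of the $\psi_k$ are disjoint, so
\begin{equation}\label{B}
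|B-t\ell_k|\leq C(1-\psi_k)|\xi_k|,\qquad 0\leq1-\psi\leq1-\psi_k .
\end{equation}
\begin{itemize}
\item \emph{Free terms.} For a free wave, the time derivative of the first integrand of $\G_0$ is
\[ \dv\big[(tw_2+x\cdot\nabla w_1+2w_1)\nabla w_1+\tfrac x2(w_2^2-|\nabla w_1|^2)\big]. \]
Let $\zeta=w_2+\frac x{|x|}\cdot\nabla w_1$. The derivatives of the two integrals in $\G_0$ are then $\int_{|x|=t}(t\zeta^2+2w_1\zeta)$ and $\int_{|x|=t}(2w_1\zeta+4w_1^2/t)$. Their sum is $t\int_{|x|=t}(\zeta+2w_1/t)^2\geq0$.

After integration by parts, the free contribution to $-\G_k'$ is
\[ \int\psi_k\big(\bd(w)+w_2\,\ell_k\cdot\nabla w_1\big)+O\Big(\int\rho_k^{-1}|\nabla_{t,x}\psi_k|\big(\bd(w)+\rho_k^2w_1^2\big)\Big). \]
The last term is $\Err$ by \eqref{psi}.

\item \emph{Nonlinear terms.} We have $N\nabla w_1=\nabla\Phi-N_2\nabla R$ and $\partial_t\Phi=N(w_2+h_1)+N_2\partial_tR$, where $\partial_tR=\sum(\dot p_k\cdot Z_k-\ell_k\cdot\nabla R_k)$. The vector field $(t,B)$ is tangent to the cone, so the boundary terms in $\Phi$ cancel. Leaving $h$ aside, the contribution of $N$ and $\Phi$ to $\G'$ is
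\begin{multline*}
\int_{|x|<t}\Big[-\psi\Phi+(1-\psi)(2Nw_1-6\Phi)+\Phi\sum_k\xi_k\cdot\nabla\psi_k-N_2\sum_k(B-t\ell_k)\cdot\nabla R_k\Big]\\
-t\sum_k\int_{|x|<t}N_2\,\dot p_k\cdot Z_k .
\end{multline*}
By \eqref{psi}, $\int(1-\psi_k)\rho_k^4w_1^2\leq C\nu\|w\|_k^2+Ct^{-2}\|w\|^2$. Using \eqref{nl1}, \eqref{nl2}, \eqref{B} and $\rho_j\rho_k^3\leq C\rho^2/t$ for $j\neq k$, we find that the first line equals $-\frac12\sum\int V_k^0w_1^2+\Err$.

\item \emph{Terms in $h$.} They are given by
\begin{multline*}
\G^1(h)=\int_{|x|<t}\Big[t(w_2h_2+\nabla w_1\cdot\nabla h_1-Nh_1)+B\cdot(h_2\nabla w_1+w_2\nabla h_1)\\
+2(1-\psi)(h_2w_1+w_2h_1)\Big]+2\int_{|x|=t}w_1h_1 .
\end{multline*}
First, $|\G^1(g)|\leq Ct\|w\|\|g\|$. Next, let $Z$ be a component of $Z_k$, and $\vec Z=(Z,-\ell_k\cdot\nabla Z)$. In $\G^1(\vec Z)$, write $N=V_kw_1+(f'(R)-V_k)w_1+N_2$ and $B=t\ell_k+(B-t\ell_k)$. The leading part is
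\[ t\int_{|x|<t}\big[\nabla w_1\cdot\nabla Z-(\ell_k\cdot\nabla w_1)(\ell_k\cdot\nabla Z)-V_kw_1Z\big]. \]
Since $L_kZ=0$, it equals minus the same integral over $|x|>t$, where $t\rho_k\leq C$ and $\psi_k=0$. This part, and the terms containing $B-t\ell_k$ or $1-\psi$, are thus bounded by a multiple of the left side of \eqref{tail}. The integral on the sphere is $O(t^{-1/2}\|w\|)$ by \eqref{trace}. The term containing $f'(R)-V_k$ is $O(t^{-2}\|w\|)$ by \eqref{inter}. Hence
\[ \G^1(\vec Z)=-t\int_{|x|<t}N_2Z+O\big(\nu\|w\|_k+t^{-1/2}\|w\|\big), \]
and \eqref{mod} gives $\G^1(h)=t\sum_k\int_{|x|<t}N_2\,m_k\cdot Z_k+\Err$.
\end{itemize}
The two terms in $tN_2Z_k$ add up to $O(t|m-\dot p|\|w\|^2)$. We have shown that $\G'\geq\sum\QQ_k(w)+\Err$. By lemma \ref{coer} and \eqref{ode}, we get $(\G+C'\beta)'\geq c\nloc w^2+\Err$ for $C'$ large. It remains to take $\nu$ and $\delta_0$ small.
\end{proof}

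\subsection{Proof of proposition \ref{energy}}

Let $\Theta=\sup_{[T,S]}t^{1/2}\|w\|$, and let $\Lambda$ be the quantity in parentheses in the proposition. Here $o(1)$ denotes a quantity which is uniformly small when $\delta_0$ is small and $T_0$ is large. Fix $\max|\ell_k|<\ell'<\ell''<1$, and set $\I(t)=\int_{|x|<\ell''t}\bd(w)$.

\begin{itemize}
\item \emph{Projections.} We have $D\leq o(1)\|w\|+\|g\|$. We integrate \eqref{ode} from $S$ for $\alpha^+$, and from $T$ for $\alpha^-$. This gives
\begin{equation}\label{alphabound}
t^{1/2}|\alpha(t)|\leq C\Lambda+o(1)\Theta\quad\text{on }[T,S].
\end{equation}

\item \emph{Upper bound of $\G$.} By H\"older's inequality, $\int_T^S\|w\|^{1/3}t^{-1}dt\leq CT^{-1/6}$. Integrating lemma \ref{mono} on $[t,S]$, we obtain
\begin{equation}\label{upper}
\G(t)\leq C\Lambda^2+C\Lambda\Theta+o(1)\Theta^2 .
\end{equation}

\item \emph{Lower bound of $\G$.} By \eqref{trace}, $\G_0=t\int_{|x|<t}\bd_0$, where
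\[ \bd_0=\frac12\Big(w_2+\frac{2w_1}t\Big)^2+\frac12|\nabla w_1|^2+\Big(w_2+\frac{2w_1}t\Big)\frac xt\cdot\nabla w_1+\frac{3w_1^2}{t^2}. \]
This density is nonnegative for $|x|<t$, and it is at least $c\,\bd(w)$ for $|x|<\ell''t$. Since $\psi_k\langle\xi_k\rangle\leq Ct^{1-2\nu}$, both $\G_k/t$ and $\int\psi_k(\bd_0-\bd(w)-w_2\,\ell_k\cdot\nabla w_1)$ are $o(1)\|w\|^2$. By \eqref{nl2} and lemma \ref{coer},
\[ \frac\G t\geq\sum_k\QQ_k(w)+\int_{|x|<t}(1-\psi)\bd_0-o(1)\|w\|^2\geq c\,\I-C|\alpha|^2-o(1)\|w\|^2 . \]
With \eqref{alphabound}, this shows that $t\I(t)$ satisfies a bound of the form \eqref{upper}.

\item \emph{Exterior region.} Let $\chi$ be a smooth function of $x/t$, with values in $[0,1]$, equal to $0$ for $|x|\leq\ell't$ and to $1$ for $|x|\geq\ell''t$. Let $\F=\int\chi(\bd(w)-\Phi)$. Then
\[ \F'=\int\partial_t\chi\,(\bd(w)-\Phi)-w_2\nabla\chi\cdot\nabla w_1-\chi N_2\partial_tR+\chi(w_2h_2+\nabla w_1\cdot\nabla h_1-Nh_1). \]
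In the region $|x|\geq\ell't$, we have $\|\rho^3\|_{L^{10/3}}+\|\rho^4\|_{L^2}\leq Ct^{-3/2}$ and $\|\Phi\|_{L^1}\leq o(1)\|w\|^2$. By \eqref{nl1} and \eqref{mod},
\[ |\F'|\leq Ct^{-1}\I+o(1)t^{-1}\|w\|^2+C\|w\|\|g\| . \]
Integrating on $[t,S]$, we see that $t\F(t)$ also satisfies a bound of the form \eqref{upper}.
\end{itemize}
Finally, $\|w\|^2\leq2\I+2\F+o(1)\|w\|^2$. Therefore $\Theta^2\leq C\Lambda^2+C\Lambda\Theta+o(1)\Theta^2$, which proves the proposition. \qed

\section{Construction of a family of multi-solitons by compactness}\label{sec:constr}

By lemma \ref{spec}(ii), for $S$ large there is a linear map $a\in\R^n\mapsto\eps^a\in\E$ such that, at time $S$, $\alpha^-(\eps^a)=a$ and $\int\eps_1^a\phi_k=0$ for all $k$. Its norm is bounded by a constant $C_*$ independent of $S$. By \eqref{inter} and \eqref{mod}, we may increase $C_*$ so that every decomposed solution satisfies
\[ \|G\|_{L^2}\leq C_*t^{-3},\qquad |\dot p|\leq C_*\|\eps\| . \]
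We set $C_1=C_0(2C_*+1)$ and $C_2=C_*C_1$. From now on, $T_0$ is increased when needed.

\begin{defi}
For $T\geq T_0$, $\M_T$ is the set of solutions on $[T,+\infty)$ which have a decomposition \eqref{decomp} such that $|\alpha^-(T)|<T^{-2}$ and, for all $t\geq T$,
\begin{equation}\label{class}
\|\eps(t)\|\leq C_1t^{-2},\qquad |p(t)|\leq C_2t^{-1}.
\end{equation}
\end{defi}

Under \eqref{class}, we have $D\leq Ct^{-3}$. So \eqref{ode} gives the transversality property
\begin{equation}\label{transv}
t^2|\alpha^-(t)|=1\quad\Longrightarrow\quad\frac d{dt}\big(t^2|\alpha^-|\big)\leq-e_0+\frac Ct<0 .
\end{equation}

\begin{prop}\label{exist}
For all $T\geq T_0$ and $|A|<T^{-2}$, there exists $u\in\M_T$ such that $\alpha^-(T)=A$.
\end{prop}

\begin{proof}
We use the topological argument of C\^ote, Martel and Merle \cite{CMM}.
\begin{itemize}
\item \emph{Uniform estimates.} Let $S>T$ and $|a|\leq1$, and solve \eqref{NLW} backwards from $\vec u(S)=\vec R^0(S)+S^{-2}\eps^a$. Let $\tau(a)$ be the infimum of the times $t\in[T,S]$ such that, for $s\in[t,S]$, the solution exists, satisfies \eqref{class} with doubled constants, and $s^2|\alpha^-(s)|\leq1$. For such a $t$, proposition \ref{energy} on $[t,S]$ gives $\|\eps(t)\|\leq C_1t^{-2}$. Since $p(S)=0$, we get $|p(t)|\leq C_2t^{-1}$ by integration. By lemma \ref{cauchy}, the solution extends beyond $\tau(a)$. Hence either $\tau=T$ or $\tau^2|\alpha^-(\tau)|=1$.

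\item \emph{Choice of $a$.} By \eqref{transv} and continuous dependence on the data, $\tau$ is continuous, and $\tau(a)=S$ when $|a|=1$. Thus $a\mapsto\tau^2\alpha^-(\tau)$ maps the closed unit ball continuously into itself, and it is the identity on the sphere. By Brouwer's theorem, it takes the value $T^2A$. Since $|T^2A|<1$, the corresponding solution $u_S$ has $\tau=T$. So it satisfies \eqref{class} on $[T,S]$, and $\alpha^-(T)=A$.

\item \emph{Passage to the limit.} On each compact interval, $\vec u_S$ is bounded in $L^\infty\E$, and $u_S$ is bounded in $X$ by lemma \ref{cauchy}. Along a sequence $S\to+\infty$, the parameters converge locally uniformly, $\vec u_S(t)\rightharpoonup\vec u(t)$ in $\E$ for all $t$, and $u_S\to u$ in $L^3_{\mathrm{loc}}$. The limit solves \eqref{NLW} in the sense of distributions and is locally in $X$. Hence $f(u)\in L^1_{\mathrm{loc}}L^2$ and $\vec u$ is continuous in $\E$. The conditions \eqref{decomp}, \eqref{class} and $\alpha^-(T)=A$ pass to weak limits. \qedhere
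\end{itemize}
\end{proof}

\section{Uniqueness of the family}\label{sec:uniq}

This section is devoted to the two following propositions.

\begin{prop}\label{rate}
If $u$ is a solution satisfying \eqref{conv}, then $u\in\M_T$ for all $T$ large enough.
\end{prop}

\begin{prop}\label{lip}
Let $T\geq T_0$ and $u,\tilde u\in\M_T$, and let $A,\tilde A$ be their values of $\alpha^-(T)$. Then
\[ \forall t\geq T,\qquad \|\vec{\tilde u}(t)-\vec u(t)\|\leq Ce^{-e_0(t-T)/2}|\tilde A-A| . \]
\end{prop}

They imply theorem \ref{main}. Indeed, by propositions \ref{exist} and \ref{lip}, $u\mapsto\alpha^-(T)$ is a bijection from $\M_T$ onto the ball $|A|<T^{-2}$, and we denote its inverse by $A\mapsto U_T^A$. The estimates of the first part follow from \eqref{class}, proposition \ref{lip} and the Lipschitz property of the decomposition. The second part is proposition \ref{rate}.

We prove proposition \ref{rate} in steps 1 and 2, and proposition \ref{lip} in steps 3 and 4.

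\subsection{Step 1: Integrability of the energy of the remainder}

Let $u$ satisfy \eqref{conv}. For large $t$, it has a decomposition \eqref{decomp}, with $|p|+\|\eps\|\to0$ and $|\dot p|\leq C\|\eps\|$.

\begin{lem}\label{L2}
One has $\int^{+\infty}\|\eps(t)\|^2dt<+\infty$.
\end{lem}

\begin{proof}
In this proof, $r$ is a large constant and $\nu$ is chosen anew. We denote by $\Err$ any quantity bounded by
\[ \big(C\nu+Cr^{-2\nu}+o(1)\big)\|\eps\|^2+C_rt^{-2}, \]
where $C$ does not depend on $\nu$ and $r$, and $o(1)\to0$ as $t\to+\infty$.
\begin{itemize}
\item \emph{Local conservation laws.} Fix $k$, and write $\ell=\ell_k$, $\xi=\xi_k$. For $v\in\E$, let
\[ \be(v)=\bd(v)-F(v_1),\qquad \bj(v)=-v_2\nabla v_1-\ell\,\be(v). \]
Then $(\partial_t+\ell\cdot\nabla)\be(\vec u)+\dv\bj(\vec u)=0$. Let $\be^0=\be(\vec R_k)$ and
\[ \be^1=\be'(\vec R_k)\eps=\nabla R_k\cdot\nabla\eps_1-f(R_k)\eps_1-(\ell\cdot\nabla R_k)\eps_2, \]
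and define $\bj^0,\bj^1$ in the same way. If $p_k$ were constant and $\eps$ solved the linearized equation around $R_k$, both $(\be^0,\bj^0)$ and $(\be^1,\bj^1)$ would satisfy the same conservation law. In our case, the two terms $\pm\be'(\vec R_k)(\dot p_k\cdot\vec Z_k)$ cancel, and \eqref{sys} gives
\[ (\partial_t+\ell\cdot\nabla)(\be^0+\be^1)+\dv(\bj^0+\bj^1)=\mathbf s, \]
where
\[ \mathbf s=\be''(\vec R_k)(\dot p_k\cdot\vec Z_k,\eps)-\sum_{j\neq k}\be'(\vec R_k)(\dot p_j\cdot\vec Z_j)-(\ell\cdot\nabla R_k)\big(N_2+(f'(R)-V_k)\eps_1+G\big). \]
We claim that $\int(1-\psi_k)|\xi||\mathbf s|=\Err$. For the first term, this is \eqref{tail}. For the second one, it follows from $\int\rho_j^4\rho_k^3+\int\rho_k^4\rho_j^3\leq Ct^{-2}$. For the third one, we use \eqref{inter}, \eqref{nl1} and $\|(1-\psi_k)\rho_k^3\|_{L^{10/3}}\leq C(\nu+r^{-3/2})$.

\item \emph{Motion of the center of energy.} Define
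\[ I_k(t)=\int(\ell\cdot\xi)\big[\psi_k\,\be(\vec u)+(1-\psi_k)(\be^0+\be^1)\big]. \]
This function is bounded in time, because $r$ is fixed and $|\xi|\nabla R_k\in L^2$. By the previous point,
\[ I_k'=\int\nabla(\psi_k\,\ell\cdot\xi)\cdot\big(\bj(\vec u)-\bj^0-\bj^1\big)+\ell\cdot\int(\bj^0+\bj^1)+\Err . \]
We have $\int\bj^0=0$, since $\dv\bj^0=0$ and $|\bj^0|\leq C\rho_k^8$. The equation $-\Delta R_k+(\ell\cdot\nabla)^2R_k=f(R_k)$ gives
\[ E_k^1:=\int\be^1=\int(\ell\cdot\nabla R_k)(\ell\cdot\nabla\eps_1-\eps_2),\qquad\text{and so}\qquad \ell\cdot\int\bj^1=(1-|\ell|^2)E_k^1 . \]
On the support of $\psi_k$, the other waves and their gradients are $O(t^{-3})$, and $\nabla(\psi_k\,\ell\cdot\xi)=\psi_k\ell+O(\nu+r^{-2\nu})$. Expanding $\bj(\vec u)$ to the second order, we obtain
\begin{equation}\label{center}
I_k'=(1-|\ell|^2)E_k^1-\int\psi_k\big(\eps_2\,\ell\cdot\nabla\eps_1+|\ell|^2\bd(\eps)\big)+\frac{|\ell|^2}2\int V_k^0\eps_1^2+\Err .
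\end{equation}

\item \emph{Energy balance.} By \eqref{conv} and conservation of energy, $E(\vec u)=\sum E(\vec R_k^0)=\sum E(\vec R_k)$. Moreover, $E(\vec R)=\sum E(\vec R_k)+O(t^{-2})$. Expanding $E(\vec R+\eps)$ with \eqref{inter} and \eqref{nl2}, we get
\begin{equation}\label{balance}
\sum_kE_k^1=-\int\bd(\eps)+\frac12\sum_k\int V_k^0\eps_1^2+\Err .
\end{equation}

\item \emph{Conclusion.} Multiply \eqref{center} by $\gamma_k^2=(1-|\ell_k|^2)^{-1}$ and sum over $k$. By \eqref{balance} and the identity $1+\gamma_k^2|\ell_k|^2=\gamma_k^2$,
\[ -\frac d{dt}\sum_k\gamma_k^2I_k=\int(1-\psi)\bd(\eps)+\sum_k\gamma_k^2\QQ_k(\eps)+\Err . \]
By lemma \ref{coer}, the right side is at least $c\|\eps\|^2-C|\alpha|^2+\Err$, with $c$ independent of $\nu$ and $r$. Take $\nu$ small, and then $r$ large. By \eqref{ode}, for $C'$ and $t$ large,
\[ \frac d{dt}\Big(C'\beta-\sum_k\gamma_k^2I_k\Big)\geq\frac c2\|\eps\|^2-C_rt^{-2}. \]
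The function in parentheses is bounded, and the lemma follows. \qedhere
\end{itemize}
\end{proof}

\subsection{Step 2: Rate of convergence}

By lemma \ref{L2}, there is a sequence $S\to+\infty$ along which $S^{1/2}\|\eps(S)\|\to0$. For $t$ large, the assumptions of proposition \ref{energy} hold on $[t,S]$, with $m=\dot p$. Letting $S\to+\infty$, we obtain
\begin{equation}\label{slave}
\|\eps(t)\|\leq C_0\big(|\alpha^-(t)|+C_*t^{-2}\big).
\end{equation}
Inserting this in \eqref{ode} gives $\frac d{dt}|\alpha^-|\leq-\frac{e_0}2|\alpha^-|+o(t^{-2})$ almost everywhere, and so $|\alpha^-(t)|=o(t^{-2})$. By \eqref{slave}, $\|\eps(t)\|\leq C_1t^{-2}$ for $t$ large. Since $p(t)\to0$, we get $|p(t)|\leq C_2t^{-1}$ by integration. Proposition \ref{rate} is proved.

\subsection{Step 3: Equation of the difference}

Let $u,\tilde u\in\M_T$, and mark with a tilde the objects attached to $\tilde u$. Set
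\[ w=\tilde\eps-\eps,\qquad q=\tilde p-p,\qquad z=\|w\|+|q|, \]
so that $z$ is comparable to $\|\vec{\tilde u}-\vec u\|$. Recall that $|\dot p|+|\dot{\tilde p}|\leq Ct^{-2}$.
\begin{itemize}
\item \emph{Source term.} The pair $w$ satisfies \eqref{sys} with the parameters $p$, with $m=\dot q$, and with
\[ g=-\sum_k\dot{\tilde p}_k\cdot\big(\vec Z_k(\tilde p)-\vec Z_k(p)\big)+(0,\ \tilde G-G+P), \]
where
\begin{align*}
P={}&\big[f(\tilde R+\tilde\eps_1)-f(\tilde R)-f(R+\tilde\eps_1)+f(R)\big]\\
&+\big[f(R+\eps_1+w_1)-f(R+\eps_1)-f(R+w_1)+f(R)\big].
\end{align*}
Both brackets are second differences of $f$, so
\[ |P|\leq C\big(\rho^3+|\eps_1|+|\tilde\eps_1|\big)^{1/3}\big(|\eps_1|+|\tilde\eps_1|\big)\big(|w_1|+|q|\rho^3\big). \]
We apply lemma \ref{cauchy} on $[t,t+1]$. With $U=R$ or $\tilde R$ and the parameters frozen at time $t$, it gives $\|\eps_1\|_X+\|\tilde\eps_1\|_X\leq Ct^{-2}$. With $U=u$, it gives $\|w_1\|_X+\sup_{[t,t+1]}z\leq Cz(t)$. By H\"older's inequality,
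\begin{equation}\label{g}
\int_t^{t+1}\|g\|\leq Ct^{-2}z(t).
\end{equation}
Since $\|g_1\|_{\dot H^1}\leq Ct^{-2}|q|$, we also get from \eqref{mod} and \eqref{class} that
\begin{equation}\label{qdot}
|\dot q_k-\mu_k(w)|\leq C\big(t^{-1}\|w\|+t^{-2}|q|\big),\qquad D\leq Ct^{-1}\|w\|+\|g\| .
\end{equation}

\item \emph{Momenta.} Let $b_k=\int(\eps_2-\ell_k\cdot\nabla\eps_1)Z_k$. From $L_kZ_k=0$ and the equation of $\eps$, we find
\begin{align*}
\dot b_k={}&\int(\eps_2-\ell_k\cdot\nabla\eps_1)(\dot p_k\cdot\partial_{p_k})Z_k+\sum_j\int Z_k\,(\ell_j+\ell_k)\cdot\nabla(\dot p_j\cdot Z_j)\\
&+\int Z_kG+\int\eps_1\,\partial_{p_k}G+\int Z_kN_2,
\end{align*}
where $N_2$ is computed at $\eps_1$. The term $j=k$ vanishes. Indeed, if $Z'$ is a component of $Z_k$, then $(\ell_k\cdot\xi_k)Z'\in\dot H^1$ and
\[ L_k\big((\ell_k\cdot\xi_k)Z'\big)=-2(1-|\ell_k|^2)\,\ell_k\cdot\nabla Z', \]
so that $\int Z_k\,\ell_k\cdot\nabla Z'=0$.

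We now compare $\dot b_k$ and $\dot{\tilde b}_k$ term by term, using \eqref{decay} and \eqref{class}. The first two terms change by at most $Ct^{-2}(\|w\|+|\dot q|)+Ct^{-4}|q|$, since $\int\rho_j^4\rho_k^3\leq Ct^{-2}$ for $j\neq k$. The next two change by at most $Ct^{-3}z$, by \eqref{inter}. For the last one, we use
\[ |\partial_{\eps_1}N_2|\leq C(\rho|\eps_1|+|\eps_1|^{4/3}),\qquad |\partial_RN_2|=|f'(R+\eps_1)-f'(R)-f''(R)\eps_1|\leq C|\eps_1|^{4/3}, \]
so it changes by at most $C(t^{-2}\|w\|+t^{-8/3}|q|)$. With \eqref{qdot}, we conclude that
\begin{equation}\label{b}
\Big|\frac d{dt}(\tilde b_k-b_k)\Big|\leq C\big(t^{-2}\|w\|+t^{-8/3}|q|\big).
\end{equation}
Moreover, $\tilde b_k-b_k\to0$ as $t\to+\infty$, and
\begin{equation}\label{b0}
|\tilde b_k-b_k-b_k^0(w)|\leq C\big(t^{-1}\|w\|+t^{-2}|q|\big).
\end{equation}
\end{itemize}

\subsection{Step 4: Control by the decaying projection and conclusion}

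From now on, $\alpha^-$ stands for $\alpha^-(w)$, so that $\alpha^-(T)=\tilde A-A$. Fix $t\geq T$. By \eqref{class}, the quantities
\[ M_w=\sup_{s\geq t}s^2\|w(s)\|,\qquad M_q=\sup_{s\geq t}s|q(s)| \]
are finite. By \eqref{g}, for $s\geq t$,
\begin{equation}\label{gbis}
\int_s^{s+1}\|g\|\leq Cs^{-3}(M_q+t^{-1}M_w).
\end{equation}
\begin{itemize}
\item \emph{Estimate of $M_w$.} Integrating \eqref{ode} on $[t,s]$, and using \eqref{qdot} and \eqref{gbis}, we get
\[ s^2|\alpha^-(s)|\leq Ct^2|\alpha^-(t)|+Ct^{-1}(M_w+M_q). \]
Proposition \ref{energy} applies to $w$ on $[s,S]$, since $\int_T^\infty|\dot q-\dot p|\leq C/T$. Letting $S\to+\infty$, we obtain
\[ s^2\|w(s)\|\leq Cs^2|\alpha^-(s)|+C(M_q+t^{-1}M_w). \]
Hence there is a constant $C_3$ such that, for $T_0$ large,
\begin{equation}\label{Mw}
M_w\leq C_3\big(t^2|\alpha^-(t)|+M_q\big).
\end{equation}

\item \emph{Estimate of $M_q$.} A direct integration of \eqref{qdot} gives only $M_q\leq CM_w$, which is not enough. However, \eqref{b} and \eqref{b0} show that
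\[ |b_k^0(w(s))|\leq Cs^{-8/3}(M_w+M_q). \]
Let $\delta>0$, let $\bar q$ be a component of $q_k$, and let $\Psi$ be given by lemma \ref{dual} for the corresponding component of $\mu_k$. By \eqref{test} and \eqref{qdot},
\[ \Big|\frac d{ds}\big(\bar q-\langle\Psi,w\rangle\big)\Big|\leq\delta s^{-2}M_w+C_\delta s^{-8/3}(M_w+M_q)+C_\delta\|g\| . \]
We integrate on $[s,+\infty)$, and use \eqref{gbis} and $|\langle\Psi,w\rangle|\leq C_\delta s^{-2}M_w$. This gives
\begin{equation}\label{Mq}
M_q\leq C\delta M_w+C_\delta t^{-2/3}(M_w+M_q).
\end{equation}

\item \emph{Conclusion.} Fix $\delta$ small in terms of $C_3$, and then take $T_0$ large. From \eqref{Mw} and \eqref{Mq}, we get $M_w+M_q\leq Ct^2|\alpha^-(t)|$. In particular, for all $s\geq t\geq T$,
\begin{equation}\label{slave2}
\|w(s)\|+s^{-1}|q(s)|\leq C|\alpha^-(t)| .
\end{equation}
By \eqref{g} and \eqref{qdot}, it follows that $\int_t^{t+1}D\leq Ct^{-1}|\alpha^-(t)|$. So \eqref{ode} gives
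\[ |\alpha^-(s)|\leq\big(e^{-e_0(s-t)}+Ct^{-1}\big)|\alpha^-(t)|\qquad\text{for }t\leq s\leq t+1 . \]
By iteration, for $T_0$ large, $|\alpha^-(t)|\leq Ce^{-e_0(t-T)/2}|\tilde A-A|$. By \eqref{slave2} and \eqref{qdot}, $\|w\|$ and $|\dot q|$ satisfy the same bound. So does $|q|$, by integration from $+\infty$. This proves proposition \ref{lip}, and hence theorem \ref{main}.
\end{itemize}

\subsection{A corollary and a remark}

\begin{cor}\label{global}
Identify two multi-solitons when they coincide for large $t$. The parametrizations $A\mapsto U_T^A$ make the set of all multi-solitons a topological manifold, which is homeomorphic to $\R^n$.
\end{cor}

\begin{proof}
By \eqref{transv}, $\M_T\subset\M_{T'}$ for $T\leq T'$. The induced map between the balls of parameters is continuous by proposition \ref{lip}, and injective by uniqueness for the Cauchy problem. It is therefore open, by invariance of domain. By proposition \ref{rate}, the set of multi-solitons is thus the union of an increasing sequence of open subsets homeomorphic to $\R^n$. By a theorem of Brown \cite{Br}, such a union is homeomorphic to $\R^n$.
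\end{proof}

\begin{rem}
Condition \eqref{conv} is the usual definition of a multi-soliton, and it fixes the limiting parameters. This is used in lemma \ref{L2}, through the boundedness of the $I_k$. Our theorem does not cover solutions which approach a sum of travelling waves only up to shifts or scales drifting with time.
\end{rem}

\end{document}
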